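\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\floatname{algorithm}{Procedure}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\last}{last}
\newcommand{\Vor}{\mathsf{Vor}}
\newcommand{\Otild}{\tilde{O}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Dynamic Nearest Neighbors in Planar Graphs,\\ Exactly and in Polylogarithmic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that exact nearest neighbor search in planar graphs can be made dynamic at polylogarithmic cost.
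Specifically, after preprocessing a weighted directed planar graph with $n$ vertices in $n^{1+o(1)}$ time, we can maintain any set of additively weighted sites under insertions and deletions, and report the site nearest to a query vertex, in polylogarithmic time per operation.
Earlier exact solutions spent about $\sqrt n$ time or more on an update or on a query. Polylogarithmic bounds were known only for approximate answers or for a fixed set of sites.
As an application we obtain, for every $k$, incremental and offline exact distance oracles with $n^{1+o(1)}/k$ update time and $\Otild(k)$ query time.
This meets the barrier of Abboud and Dahlgaard [FOCS 2016] along the entire tradeoff curve.
\end{abstract}

\section{Introduction}

Finding the nearest of a set of sites is among the most basic tasks in any metric space.
In a road network the sites may be open stores or available vehicles. The network rarely changes, but the sites come and go all the time.
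One would like to process the network once, in about the time it takes to read it, and from then on handle each insertion, deletion and query about as fast as a search tree would.

In this paper we show that this is possible in planar graphs, with no approximation.
A \emph{site} is a vertex $s$ with a real weight $\omega(s)$, chosen when the site is inserted.
The site \emph{nearest} to a vertex $v$ is the one minimizing $\omega(s)+\dist(s,v)$.
Distances towards the sites are handled by reversing the graph.
Throughout, $\Otild(\cdot)$ hides factors polylogarithmic in $n$.

\begin{theorem}\label{thm:main}
A directed planar graph with $n$ vertices and non-negative real edge lengths can be preprocessed in $n^{1+o(1)}$ expected time and $n^{1+o(1)}$ space so that the following holds.
Any set $S$ of sites can be maintained in $\Otild(|S|)$ additional space, under insertions and deletions in $\Otild(1)$ expected amortized time, so that the site nearest to a given vertex, and its distance, are reported in $\Otild(1)$ time.
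With high probability, all answers in a polynomially long sequence of operations are correct, even if the sequence is chosen adaptively.
\end{theorem}

The preprocessing does not depend on the sites, so any number of sets can share it.
Keeping one set per label gives an exact \emph{vertex-labeled} distance oracle of size $n^{1+o(1)}$ in which queries and label changes take polylogarithmic time.

\paragraph{History of Nearest Neighbor Search in Planar Graphs}
Vertex-labeled oracles were introduced in ICALP 2011 by Hermelin, Levy, Weimann and Yuster~\cite{HLWY}.
For planar graphs, most of the subsequent work concerns $(1+\epsilon)$-approximate answers, with fixed labels~\cite{LMN,MS} or with changing ones~\cite{LOPSZ,LM}.
In particular, Laish and Mozes~\cite{LM} support approximate queries and label changes in polylogarithmic time.

Much less was known about exact answers.
In LATIN 2018, Eppstein, Goodrich and Mamano~\cite{EGM} used a separator hierarchy to support insertions, deletions and queries in $\Otild(\sqrt n)$ time with $O(n^{3/2})$ space.
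Charalampopoulos and Karczmarz~\cite{CK} obtained polylogarithmic queries, even in a changing graph, with a larger polynomial update time.
In ISAAC 2021, Evald, Fredslund-Hansen and Wulff-Nilsen~\cite{EFW} gave an exact vertex-labeled oracle for undirected planar graphs with $n^{1+o(1)}$ space and $\Otild(1)$ query time. Their labels are fixed.
To our knowledge it was open whether exact updates and queries can both take $O(n^{1/2-\epsilon})$ time, even in undirected graphs and without site weights.

\paragraph{Additional related work}
For points in the Euclidean plane, the corresponding question was settled by Chan~\cite{Chan}.
His method has been extended to other distance functions of constant algebraic complexity~\cite{KMRSS}, and to geodesic distances in a simple polygon~\cite{AAS}.
These results rely on finding quickly where two bisectors meet.
In a planar graph a bisector may have $\Theta(n)$ edges, and it depends on weights that are unknown at preprocessing time.

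For distances between two given vertices, a line of work summarized in~\cite{JACM} led to exact oracles with $n^{1+o(1)}$ space and polylogarithmic query time.
Mozes and Prigan~\cite{MP} recently showed how to construct these oracles in $n^{1+o(1)}$ time.

\paragraph{Voronoi Diagrams}
The Voronoi diagram of a set of sites partitions the vertices into \emph{cells} according to their nearest site.
Its shape is governed by the \emph{trichromatic} faces, whose vertices lie in three different cells.
Starting with Cabello~\cite{Cabello}, several papers~\cite{GKMSW,BGMPW,MP} showed how to preprocess a graph so that a diagram can be computed in time nearly linear in the number of sites.
All of them need the sites to lie on one or a few faces that are fixed in advance.

Our starting point is the \emph{tree elimination} idea of Mozes and Prigan~\cite{MP}.
They find a trichromatic face by a centroid search in the shortest path tree of a single site, a tree that does not depend on the other sites or on the weights.
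A centroid edge defines a fundamental cycle in the dual tree, made of two paths.
The cell of the site contains a prefix of each path, and the two \emph{critical edges} at which these prefixes end reveal which side of the centroid to discard.

\subsection{Our Results and Techniques}

We turn tree elimination into a tool that needs no assumption on where the sites are.
This yields the Voronoi diagram of any $k$ weighted sites, with point location, in $\Otild(k)$ time.

Our first step is to exchange the roles of the two trees.
We eliminate parts of the dual tree, so the two paths on which we look for critical edges are ordinary shortest paths.
We also make the search abstract.
Its target is an unknown face, and its only source of information is a \emph{side oracle} that tells on which side of a fundamental cycle the face lies.
Suppose that a spanning tree $T$ is a \emph{patchwork}, meaning that it is assembled from connected parts of other trees that we already know how to search.
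We show that the critical edges translate one question about such a tree into at most two questions about $T$.
So $T$ can be searched as well, after a computation that is nearly linear in the number of patches (Section~\ref{sec:patch}).

We apply this twice.
The cells of a Voronoi diagram, joined by a few edges, form a patchwork of the shortest path trees of the sites.
Searching it cuts the graph into pieces, which we call trapezoids.
A new site can take over a vertex of a trapezoid only if it lies in the trapezoid or takes over one of four special vertices.
Random sampling then gives point location (Section~\ref{sec:voronoi}).
For this we need to search the shortest path tree of \emph{every} vertex.
But in a recursive decomposition of the graph, each such tree is itself a patchwork of trees rooted at boundary vertices.
Each level multiplies the cost of a search by only four, so we can afford $\log\log n$ levels (Section~\ref{sec:all}).
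Finally, the trapezoids supply what Chan's method needs in order to support deletions (Section~\ref{sec:dynamic}).

Several ingredients besides tree elimination come from earlier work.
Coarse shortest path trees over a recursive decomposition are used in~\cite{MP}.
The correspondence between Voronoi edges and intervals of a tree traversal appears in~\cite{GKMSW}, and was recently exploited by Zheng and Prigan~\cite{ZP}.
Our trapezoids are close to the diamonds of Pilipczuk, van Leeuwen and Wiese~\cite{PLW}, who analyzed them under random sampling in order to design approximation schemes.
Point location through samples and conflict lists goes back to Clarkson and Shor~\cite{Clarkson,CS}.
The deletion scheme is Chan's~\cite{Chan}; we prove it again only because our setting is not geometric.

\paragraph{Application to dynamic distance oracles}
Theorem~\ref{thm:main} lets us run Dijkstra's algorithm on the distances among $k$ vertices without inspecting all $k^2$ of them.

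\begin{theorem}\label{thm:extra}
After $n^{1+o(1)}$ expected preprocessing time, the following is possible for a graph $G$ as in Theorem~\ref{thm:main}.
Given a vertex $u$ and a set $F$ of $k\ge1$ additional edges of non-negative length, we can build in $\Otild(k)$ expected time a structure that, with high probability, reports $\dist_{G+F}(u,v)$ for any $v$ in $\Otild(1)$ time.
The graph $G+F$ need not be planar.
\end{theorem}

\begin{corollary}\label{cor:tradeoff}
Consider a directed graph with $n$ vertices and $O(n)$ edges of non-negative length that remains planar under edge insertions and deletions.
Suppose that the deletion time of an edge, if any, is known when the edge appears.
For every $1\le k\le n$ there is a randomized exact distance oracle with $n^{1+o(1)}$ preprocessing time, $n^{1+o(1)}/k$ amortized update time and $\Otild(k)$ query time.
Until the next update, further queries from the same source take $\Otild(1)$ time.
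\end{corollary}

The corollary covers both the incremental and the offline setting.
Abboud and Dahlgaard~\cite{AD} showed that if the product of update time and query time is $O(n^{1-\epsilon})$, even offline, then min-plus matrix products can be computed in truly subcubic time.
Das, Probst Gutenberg and Wulff-Nilsen~\cite{DPW} met this barrier, with $\Otild(\sqrt n)$ time per operation, for offline and incremental weight changes.
Using the oracle of~\cite{MP} directly gives $\Otild(k^2)$ query time for our update time.
Corollary~\ref{cor:tradeoff} meets the barrier at every query time, and the embedding may change freely.
It does not handle unannounced deletions of \emph{edges}. In Theorem~\ref{thm:main}, deletions of \emph{sites} are fully online.

\section{Preliminaries}\label{sec:prelim}

As in~\cite{MP}, standard transformations let us assume that the input graph $G$ is connected, embedded, triangulated and of bounded degree.
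Each edge has two \emph{darts}, one in each direction. Darts that must not affect distances get a symbolic infinite length.
We apply the lexicographic perturbation of Erickson, Fox and Lkhamsuren~\cite{EFL}.
Lengths become positive vectors of constant dimension, one coordinate of which counts edges, and shortest paths become unique in every subgraph.
Lengths are only added, subtracted and compared, so we keep treating them as numbers.

We write $\pi(s,v)$ for the shortest $s$-to-$v$ path, and $T_s$ for the shortest path tree rooted at $s$.
The depth of $v$ in $T_s$ can be read from $\dist(s,v)$.
A vertex $w$ is an ancestor of $v$ in $T_s$ if and only if $\dist(s,w)+\dist(w,v)=\dist(s,v)$. Every vertex counts as its own ancestor.
We obtain distances from the following oracle.

\begin{theorem}[{\cite[Theorem 1.1]{MP}}]\label{thm:oracle}
An exact distance oracle for $G$ with size $n^{1+o(1)}$ and query time $\log^{2+o(1)}n$ can be constructed in $n^{1+o(1)}$ time.
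\end{theorem}

\paragraph{Tours and cotrees.}
A dart is located at its tail.
A \emph{corner} is the angle between two consecutive darts at a vertex, and it belongs to one face.
A \emph{triangulation} is a connected plane multigraph in which every face has three corners.
Let $T$ be a spanning tree of a triangulation.
The duals of the non-tree edges form a tree $T^*$ on the faces, called the \emph{cotree}. Its degrees are at most three.

Walking around $T$ gives its \emph{tour}, a cyclic sequence in which corners and darts alternate and each appears once.
At a tree dart the walk moves along the edge to a corner at the head, and stays in the same face.
At a non-tree dart it crosses the edge, and stays at the same vertex.
We use the following standard facts.
\begin{enumerate}[label=(T\arabic*),itemsep=1pt]
\item The faces of the corners, read along the tour, form an Euler tour of $T^*$. In particular, the two darts of a non-tree edge $e$ cut the tour into two intervals, the \emph{sides} of $e$, which correspond to the two components of $T^*-e^*$.
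\item For a tree edge $e$, the corners at the vertices of each component of $T-e$ form an interval of the tour.
\item Let $C$ be a connected subtree of $T$. The cyclic order of the corners and darts at the vertices of $C$ depends only on $C$ and on the order of the darts around these vertices. For a dart $d$ located outside $C$, call the first dart of the tree path from $C$ to the tail of $d$ the \emph{exit dart} of $d$. Then $d$ and its exit dart lie between the same two consecutive corners of $C$.
\end{enumerate}

A \emph{side oracle} for a face $f$, with respect to $T$, receives a non-tree edge and tells which of its sides contains the corners of $f$.

\begin{definition}[navigable tree]
A rooted spanning tree of a triangulation is \emph{$(q,t)$-navigable} if it supports the following operations.
\begin{enumerate}[label=\textup{(N\arabic*)},itemsep=1pt]
\item Report the depth of a vertex, its parent edge, or its ancestor at a given depth, in $\Otild(1)$ time.
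\item \textsc{FaceSearch}: given a side oracle for an unknown face $f$, return $f$ using at most $q$ calls and at most $t$ time outside the calls. These bounds must hold even if the answers are consistent with no face, in which case the output is arbitrary.
\end{enumerate}
We always take $q\ge\log n$. The tree is \emph{navigable} if $q$ and $t$ are $\Otild(1)$.
\end{definition}

With (N1) we can compare the tour positions of two corners or darts in $\Otild(1)$ time.
We find the lowest common ancestor (LCA) $w$ of their vertices by binary search on the depth.
We then replace each one that is not located at $w$ by the dart from $w$ towards it, and consult the order around $w$.

\paragraph{Separators and recursive decompositions.}
Let $m=\lceil\log\log n\rceil$ and $r_i=n^{i/m}$.
We use a recursive $(r_1,\dots,r_m)$-division with few holes, which can be computed in linear time~\cite{KMS}.
The only region of level $m$ is $G$.
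For $1\le i<m$, each region of level $i+1$ is the union of $O(r_{i+1}/r_i)$ regions of level $i$, its \emph{children}, and there are $O(n/r_i)$ regions of level $i$ in total.
A region $Q$ of level $i$ is a connected subgraph with $O(r_i)$ vertices.
Its \emph{boundary} $\partial Q$ consists of the $O(\sqrt{r_i})$ vertices that it shares with other regions of that level. Its other vertices are \emph{internal}.
The boundary lies on $O(1)$ faces of $Q$, called holes, and the faces around an internal vertex are the same in $Q$ as in $G$.

We obtain a triangulation $Q^\triangle$ by adding \emph{dummy} edges inside the holes.
Paths may not use dummy edges, so distances in $Q^\triangle$ are those of $Q$.
We write $T^Q_s$ for the shortest path tree of $s$ in $Q$, viewed as a spanning tree of $Q^\triangle$.

\paragraph{Multiple-source shortest paths.}
The base case of our searches is provided by the multiple-source shortest paths (MSSP) algorithm~\cite{Klein,CCE}.

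\begin{lemma}\label{lem:mssp}
A region $Q$ can be preprocessed in $\Otild(|Q|)$ time so that, for every $s\in\partial Q$, the tree $T_s^Q$ is $(O(\log n),\Otild(1))$-navigable and distances from $s$ in $Q$ are available in $\Otild(1)$ time.
\end{lemma}
\begin{proof}
For each hole, MSSP provides the distances, together with a sequence of $O(|Q|)$ edge changes that leads through the trees of all vertices of the hole.
We apply these changes to top trees~\cite{AHLT} representing the tree and its cotree in $Q^\triangle$.
Top trees support links, cuts, jumps along a path and finding a centroid, all in logarithmic worst-case time.
We make them fully persistent, at a logarithmic overhead, by keeping their memory in a balanced search tree with path copying.
This gives (N1).
For (N2), note that the cotree has degree at most three, so an edge at its centroid splits it in a balanced way.
We ask the oracle about this edge, cut it in a temporary version, and continue in the indicated component until a single face is left.
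\end{proof}

\paragraph{Voronoi diagrams.}
We assume that the sites of a set are at distinct vertices. Otherwise we keep the sites of each vertex in a heap and expose only the best one.
Fix any priority order on the sites.
A site $s'$ \emph{beats} a site $s$ at $v$ if $\omega(s')+\dist(s',v)<\omega(s)+\dist(s,v)$, or if equality holds and $s'$ has higher priority.
It beats a set $R$ of sites at $v$ if it beats every site of $R$ there.
The \emph{owner} of $v$ in $R$ is the site of $R$ that beats all the others at $v$, and the cell $\Vor(s)$ is the set of vertices owned by $s$.
The triangle inequality gives the following.

\begin{proposition}\label{prop:beat}
If $w\in\pi(s,v)$ and $s'$ beats $s$ at $w$, then $s'$ beats $s$ at $v$.
\end{proposition}

Equivalently, a site $s$ that beats another site at $v$ does so all along $\pi(s,v)$.
Hence a non-empty cell $\Vor(s)$ spans a connected subtree of $T_s$ that contains $s$.

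\section{Searching for a Face in a Patchwork of Trees}\label{sec:patch}

In this section we show that a tree assembled from parts of navigable trees can itself be searched.
Let $T$ be a spanning tree of a triangulation $H$, and suppose that $\mu\ge1$ of the darts are \emph{marked}.
Removing the marked darts cuts the tour into $\mu$ intervals, which we call \emph{segments}.
Each segment begins and ends with a corner.

\begin{definition}[patchwork]
The marked tree $T$ is a \emph{patchwork} if every segment $A$ with more than one corner comes with a \emph{patch} $C$ and a \emph{template} $T'$ such that:
\begin{enumerate}[itemsep=1pt]
\item $C$ is a connected subtree of $T$, and all corners of $A$ are at vertices of $C$;
\item $T'$ is a rooted spanning tree of a triangulation $H'$ that has the same darts and faces as $H$ around each vertex of $C$;
\item $C$ is also a subtree of $T'$, and its topmost vertex in $T'$ is known.
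\end{enumerate}
The \emph{basic operations} of a patchwork are testing membership in a patch, comparing tour positions in $T$ or in a template, and the operations \textup{(N1)} of a template.
\end{definition}

We will partition $T^*$ into connected sets of faces called \emph{trapezoids}.
A corner belongs to the trapezoid that contains its face.

\begin{theorem}\label{thm:patch}
Let $T$ be a patchwork with $\mu$ marked darts, whose templates are $(q,t)$-navigable and whose basic operations take time $\tau$.
In $O(\mu(t+q\tau\log n))$ time we can partition $T^*$ into $O(\mu)$ trapezoids so that the following holds.
\begin{enumerate}[label=\textup{(\alph*)},itemsep=1pt]
\item Each trapezoid either is a single known face, or its corners form at most two known intervals of the tour, each inside one segment.
\item The trapezoid of a given corner can be found by $O(\log n)$ comparisons with stored darts.
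\item \textsc{FaceSearch} on $T$ takes $4q+O(\log n)$ calls and $2t+O(q\tau\log n)$ time.
\end{enumerate}
\end{theorem}

We first find a face when a segment containing one of its corners is known.
We then use this procedure to build the trapezoids, which in turn tell us where to look.

\subsection{The Procedure {\sc SegmentSearch}}

Let $A$ be a segment with patch $C$ and template $T'$.
Suppose we have a side oracle with respect to $T$ for a face $f$ that has a corner in $A$.
Then $f$ is also a face of $H'$.
The procedure \textsc{SegmentSearch} runs \textsc{FaceSearch} on $T'$, and answers its questions using Procedure~\ref{alg:rule}.

\paragraph{Critical darts}
Let $e$ be an edge of $H'$ that is not in $T'$ and has at least one endpoint outside $C$. Let $d_1,d_2$ be its darts.
The \emph{critical dart} $x_j$ is $d_j$ if the tail of $d_j$ is in $C$, and otherwise it is the exit dart of $d_j$ in $T'$.
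In both cases the tail of $x_j$ is in $C$ and its head is not.

A critical dart can be found with $O(\log n)$ basic operations.
Let $z$ be the topmost vertex of $C$, and let $v\notin C$ be the tail of $d_j$.
If $v$ is not a descendant of $z$ in $T'$, then $x_j$ leads from $z$ to its parent.
Otherwise, the vertices of $C$ form a prefix of the $z$-to-$v$ path in $T'$, and binary search finds the end of this prefix.

\begin{algorithm}[h]
\caption{\textsc{TemplateDecisionRule}$(e)$}\label{alg:rule}
\textbf{Input:} An edge $e$ of $H'$ that is not in $T'$.\\
\textbf{Output:} The side of $e$, in the tour of $T'$, that contains the corners of $f$.
\begin{algorithmic}[1]
\If{both endpoints of $e$ are in $C$}
  \State \Return the answer of the oracle for $e$
\EndIf
\State $I\gets A$
\For{each of the two critical darts $x$ of $e$}
  \If{$x$ lies in $I$}
    \State Ask the oracle about the edge of $x$
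    \State Cut $I$ at $x$, and keep the part on the side of $f$
  \EndIf
\EndFor
\State \Return the side of $e$ that contains the first corner of $I$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:segment}
If $f$ has a corner in $A$, then \textsc{SegmentSearch} returns $f$.
In any case it makes at most $2q$ calls and takes $t+O(q\tau\log n)$ time.
\end{lemma}
\begin{proof}
Each of the at most $q$ executions of the rule makes at most two calls and $O(\log n)$ basic operations. This gives the bounds.
For correctness, fix a corner $c$ of $f$ in $A$.

Suppose that both endpoints of $e$ are in $C$.
Then $e$ is an edge of $H$. It closes a cycle with $C$, so it is not in $T$, and the call is legal.
By (T3), the corner $c$ and the two darts of $e$ have the same cyclic order in the tours of $T$ and $T'$. So the answer is correct.

In the other case, we claim that $I$ always contains $c$.
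Let $x$ be a critical dart in $I$.
It is not a dart of $T$, since otherwise the next corner of $A$ would be at its head, which is outside $C$.
The reverse of $x$ is located outside $C$, so it is not in $A$.
Therefore the two parts into which $x$ cuts $I$ lie on opposite sides of the edge of $x$, and the oracle identifies the part containing $c$.

At the end, $I$ contains $c$ and neither critical dart.
The corners of $I$ are consecutive among the corners of $C$.
By (T3), neither dart of $e$ appears in the stretch of the tour of $T'$ from the first corner of $I$ to the last.
So all corners of $I$ are on the same side of $e$ as $c$.
\end{proof}

\subsection{Computing the Trapezoids}

\begin{proof}[Proof of Theorem~\ref{thm:patch}]
Call a face a \emph{terminal} if it contains the first or the last corner of a segment.
Let $c_0$ be the first corner of some segment, and root $T^*$ at the face of $c_0$.
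The \emph{nodes} are the terminals together with their pairwise LCAs in $T^*$. This set is closed under taking LCAs.

By (T1), the tour that starts at $c_0$ is an Euler tour of $T^*$.
The LCA of two faces is the shallowest face visited between their occurrences.
So to obtain all nodes it suffices to take the LCAs of consecutive end corners of segments. In particular there are $O(\mu)$ nodes.
Two corners separated only by a marked dart belong to equal or adjacent faces, and contribute nothing new.
It remains to find, for each segment $A$ with first corner $c$ and last corner $c'\ne c$, the LCA $f$ of their faces.

The face $f$ is visited between $c$ and $c'$, so it has a corner in $A$.
It is also the median in $T^*$ of the faces of $c_0$, $c$ and $c'$.
Hence, for any non-tree edge, $f$ lies on the side that contains at least two of these three corners (counted with multiplicity).
This is a side oracle that costs $O(1)$ basic operations, and Lemma~\ref{lem:segment} finds $f$.

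Delete from $T^*$ the $O(\mu)$ edges incident to nodes, and let the trapezoids be the resulting components.
Each node is a trapezoid by itself.
Any other trapezoid has one node directly above it and, by closure under LCAs, at most one directly below it.
It is thus incident to at most two deleted edges, and by (T1) its corners form at most two intervals.
These intervals contain no marked dart, because the corners next to a marked dart belong to terminals.

We sort the darts of the deleted edges in tour order.
By (T1) they form a system of balanced parentheses.
One scan recovers the intervals of all trapezoids, and the tree in which the deleted edges connect the trapezoids.
This proves (a) and (b), within the stated time.

The tree of trapezoids has degree at most three, and we store an edge centroid decomposition of it.
To perform \textsc{FaceSearch}, we descend this decomposition and find the trapezoid of $f$ with $O(\log n)$ calls.
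If it is a node, we are done.
Otherwise $f$ has a corner in one of at most two known segments, and we run \textsc{SegmentSearch} on both.
A returned face is $f$ if and only if it is a face of $H$ that agrees with the oracle on each of its at most three non-tree edges.
This proves (c).
\end{proof}

\section{Computing a Voronoi Diagram of Arbitrary Sites}\label{sec:voronoi}

In this section $H$ is either $G$ or the triangulation $Q^\triangle$ of a region, and distances and shortest path trees refer to $H$.
We assume that the trees of the sites are navigable. Section~\ref{sec:all} removes this assumption.

\begin{theorem}\label{thm:static}
Let $S$ be a set of sites in $H$.
Suppose that for each $s\in S$ the tree $T_s$ is navigable and distances from $s$ are available in $\Otild(1)$ time.
In $\Otild(|S|)$ expected time we can build a structure of size $\Otild(|S|)$ that reports the owner of any vertex in $\Otild(1)$ time.
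Within the same time we can list the trichromatic faces of the Voronoi diagram of $S$.
The results are always correct.
\end{theorem}

We construct trapezoids for a sequence of random samples of $S$, from the sparsest to the densest.
The trapezoids of each sample provide the owner queries needed to handle the next one.

\subsection{The Voronoi Patchwork}

\begin{lemma}\label{lem:vorpatch}
Let $R\subseteq S$ be non-empty, and suppose that owners in $R$ can be found in $\Otild(1)$ time.
In $\Otild(|R|)$ time we can set up a patchwork $T$ with $O(|R|)$ marked darts, whose patches are the non-empty cells of $R$, whose templates are the trees of their sites, and whose basic operations take $\Otild(1)$ time.
Comparing two tour positions requires no owner query if the owners of their vertices are known.
\end{lemma}
\begin{proof}
A site has a non-empty cell if and only if it owns its own vertex. We ignore the other sites.
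Fix a vertex $z$.
For each site $s$ that does not own $z$, use binary search to find the edge at which $\pi(s,z)$ leaves $\Vor(s)$. Call it a \emph{link}.
The link enters the cell of some site $s'$, and by Proposition~\ref{prop:beat}, $s'$ beats $s$ at $z$.
So following links never returns to a cell, and it ends in the cell of $z$.
Hence the links, together with the subtrees of the trees $T_s$ spanned by the cells, form a spanning tree $T$.

Mark both darts of every link, and one arbitrary dart.
The tour changes cells only at links, so every segment stays in one cell $\Vor(s)$.
We take this cell as its patch and $T_s$ as its template. A membership test is an owner query.

By (T3), the corners and darts of $\Vor(s)$ have the same cyclic order in $T$ as in $T_s$.
We sort the marked darts of each cell in this order.
The tour of $T$ follows the order of a cell until it reaches a link dart, and resumes after the reverse dart in the other cell.
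We can therefore list all segments in tour order.
Given a corner or a dart at a vertex with owner $s$, binary search using comparisons in $T_s$ locates it among the segments.
Positions inside one segment are also compared in $T_s$.
\end{proof}

The tree $T$ remains a patchwork if more darts are marked.
Consider the trapezoids given by Theorem~\ref{thm:patch} for any such marking.
If a trapezoid is given as a single face, its \emph{witnesses} are the vertices of this face.
Otherwise, they are the vertices of the first and last corners of its intervals.
So a trapezoid has at most four witnesses.

\begin{lemma}\label{lem:conflict}
Let $v$ be a vertex with a corner in a trapezoid $\Delta$, and let $p$ be a site that beats $R$ at $v$.
Then $p$ beats $R$ at a witness of $\Delta$, or all corners at $p$ belong to $\Delta$.
\end{lemma}
\begin{proof}
If $\Delta$ is given as a single face, then $v$ is a witness.
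Otherwise, assume that $p$ beats $R$ at no witness.
We claim that if $p$ beats $R$ at a vertex $w$ that has a corner in $\Delta$, then all corners at $w$ are in $\Delta$.

Let $I$ be an interval of $\Delta$ containing a corner at $w$, and let $x,y$ be the vertices of its first and last corners.
Since $I$ lies inside a segment, $x$, $y$ and $w$ are in one cell $\Vor(s)$.
Suppose that $w$ is on the path between $x$ and $y$ in $T$.
This path lies in $T_s$, so $w$ is an ancestor of one of its ends in $T_s$, say of $x$.
By Proposition~\ref{prop:beat}, $p$ beats $s$ at $x$.
As $s$ owns $x$, the site $p$ beats $R$ at a witness, a contradiction.

So some edge of $T$ separates $w$ from both $x$ and $y$.
By (T2), the corners of the component of $w$ form an interval of the tour.
This interval meets $I$ and contains neither end of $I$, so it is contained in $I$. The claim follows.

The site $p$ beats $R$ at every vertex of $\pi(p,v)$.
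If all corners at a vertex are in $\Delta$, then each of its neighbors has a corner in $\Delta$, because the two share a face.
Applying the claim along $\pi(p,v)$, from $v$ back to $p$, shows that all corners at $p$ are in $\Delta$.
\end{proof}

\subsection{Point Location}

\begin{proof}[Proof of Theorem~\ref{thm:static}]
Fix one \emph{home corner} at every vertex. By the trapezoid of a vertex we mean the one containing its home corner.
Let $J=\lceil\log_2|S|\rceil$ and $R_0=S$.
For $1\le j\le J$, obtain $R_j$ by keeping each site of $R_{j-1}$ independently with probability $1/2$. Let $R_{J+1}=\emptyset$.
For $j=J+1,\dots,0$ we build \emph{layer} $j$.
It consists of trapezoids $\Delta$ with lists $L(\Delta)\subseteq S$ that have the following property.
\begin{quote}
$(*)$ Every site that beats $R_j$ at $v$ is in the list of the trapezoid of $v$ in layer $j$.
\end{quote}
For $j\ge1$ we also store $L(\Delta)\cap R_{j-1}$.
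If $R_j$ is empty, the layer has a single trapezoid, whose list is $S$.

\emph{Queries.}
Suppose we know the owner of $v$ in $R_{j+1}$, if there is one, and the trapezoid $\Delta$ of $v$ in layer $j+1$.
By $(*)$, the owner of $v$ in $R_j$ is either the known owner or a site of $L(\Delta)\cap R_j$, and we try them all.
Given this owner, Theorem~\ref{thm:patch}(b) and Lemma~\ref{lem:vorpatch} locate $v$ in layer $j$.
No further owner query is needed, since we keep the owners of the stored darts.
Thus one pass over the layers finds the owner of $v$ in $S$.
Note that finding owners in $R_j$ uses only the layers with index greater than $j$.

\emph{Construction.}
By the last remark, we may apply Lemma~\ref{lem:vorpatch} to $R_j$ when we come to build layer $j$.
Sort the home corners of the sites of $S$ along the tour.
Mark the dart that follows every $2^j$-th of them, and the dart that follows the last one.
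Each segment now contains at most $2^j$ of these corners.
Compute the trapezoids by Theorem~\ref{thm:patch}.
Let $L(\Delta)$ consist of the sites of $S\setminus R_j$ that have their home corner in $\Delta$ or beat $R_j$ at a witness of $\Delta$.
Lemma~\ref{lem:conflict} gives $(*)$.
A site that beats $R_j$ at a witness $y$ also beats $R_{j+1}$ at $y$.
So we find all such sites by scanning the list of the trapezoid of $y$ in layer $j+1$.

\emph{Analysis.}
The following bounds hold simultaneously with high probability, that is, with probability $1-n^{-c}$ for any desired constant $c$.
First, $|R_j|=O(|S|/2^j+\log n)$, so layer $j$ has $O(|S|/2^j+\log n)$ trapezoids.
Second, for $j\le J$, the probability that $R_j$ misses the $a2^j$ sites nearest to a given vertex is at most $e^{-a}$.
By a union bound, at every vertex only $O(2^j\log n)$ sites beat $R_j$.
With Theorem~\ref{thm:patch}(a) this gives $|L(\Delta)|=O(2^j\log n)$, which trivially holds for $j=J+1$ as well.
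Third, the lists of layer $j$ are determined by $R_j$.
Given $R_j$, each site outside it belongs to $R_{j-1}$ independently with probability at most $2^{1-j}$.
By Chernoff's bound, $|L(\Delta)\cap R_{j-1}|=O(\log n)$.

It follows that a query spends $\Otild(1)$ time in each layer, and that each layer takes $\Otild(|S|)$ time and space.
We restart the construction if a sample or a list exceeds its bound.

Finally, a trapezoid made of at most two intervals, each inside a segment, meets at most two cells.
So every trichromatic face is one of the single faces of layer $0$, and we test them all.
\end{proof}

The lists will also be our means of handling deletions.
A \emph{$K$-cover} of $S$ is a family of subsets of $S$ such that, for every vertex $v$, one subset contains all of the $\min(K,|S|)$ sites nearest to $v$.

\begin{corollary}\label{cor:cover}
Under the assumptions of Theorem~\ref{thm:static}, for any $j\ge0$ we can compute in $\Otild(|S|)$ expected time a family of lists, each of size $O(2^j\log n)$ and of total size $\Otild(|S|)$, that is a $2^j$-cover of $S$ with high probability.
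\end{corollary}
\begin{proof}
If $2^j\ge|S|$, take the single list $S$.
Otherwise, collect the lists of layer $j+1$ from $O(\log n)$ independent constructions.
In each one, $R_{j+1}$ misses the $2^j$ sites nearest to a given vertex $v$ with probability at least $1/2$, and at least $1/3$ after accounting for restarts.
When this happens, $(*)$ places all these sites in one list.
A union bound over $v$ completes the proof.
\end{proof}

\section{Navigating the Shortest Path Trees of All Vertices}\label{sec:all}

We now remove the assumption made in Section~\ref{sec:voronoi}.

\begin{theorem}\label{thm:all}
The graph $G$ can be preprocessed in $n^{1+o(1)}$ expected time and $n^{1+o(1)}$ space so that $T_u$ is navigable for every vertex $u$.
\end{theorem}

We start by building the oracle of Theorem~\ref{thm:oracle} and applying Lemma~\ref{lem:mssp} to all regions of levels $1,\dots,m-1$.
For each vertex and level we record the region to which the vertex is internal, if there is one.

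The \emph{level} of a vertex $u$ is the largest $i$ such that $u$ is on the boundary of a region of level $i$, or $0$ if there is none.
A vertex $u$ of level $i$ is internal to a unique region $P$ of level $i+1$.
Let $W$ be the union of the boundaries of the children of $P$, or the set of all vertices of $P$ if $i=0$.
Then $W$ contains $u$ and $\partial P$, and $|W|=O(n^{1/m}\sqrt{r_i})$.
We handle the vertices in decreasing order of level.
So we fix $u$, $P$ and $W$, and assume that all vertices of higher level have been handled. These include all of $\partial P$.

\subsection{Patches and Templates}

For a vertex $v$, let $\last(v)$ be the last vertex of $W$ on $\pi(u,v)$.
Consider a component $C$ of $T_u-W$.
All its vertices have the same value $s$ of $\last$, namely the parent of its topmost vertex.
Since $C$ is connected and avoids $W$, there are two cases.
\begin{enumerate}[itemsep=1pt]
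\item All vertices of $C$ are internal to one child $Q$ of $P$. Then $s\in\partial Q$, and $\pi(s,v)$ lies in $Q$ for every $v\in C$. The template of $C$ is $T^Q_s$.
\item No vertex of $C$ is in $P$. Then $s\in\partial P$, so the level of $s$ is higher than that of $u$. The template of $C$ is $T_s$.
\end{enumerate}
In both cases, uniqueness of shortest paths implies that the template contains the $s$-to-$v$ path of $T_u$ for every $v\in C$.
Given $v\notin W$ and $\last(v)$, the template is identified in constant time.

Mark both darts of every edge incident to $W$. There are $O(|W|)$ such darts.
A segment with more than one corner contains only darts of edges that avoid $W$, so it stays in one component of $T_u-W$.
We obtain the following.

\begin{proposition}\label{prop:tu}
With this marking, $T_u$ is a patchwork whose patches are components of $T_u-W$.
\end{proposition}

\subsection{The Basic Operations}

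We first reduce the basic operations to the evaluation of $\last$.
The depth of a vertex in $T_u$ is given by the distance oracle.
Its parent edge is found by testing its $O(1)$ incident edges with the oracle.
For each $w\in W\setminus\{u\}$ with parent $w'$ in $T_u$, we store $\last(w')$.
These values define a tree on $W$, which we equip with jump pointers.

Suppose we want the ancestor of $v$ at depth $h$.
If $\depth(\last(v))>h$, we use the jump pointers to find the shallowest ancestor of $v$ in $W$ whose depth exceeds $h$, and we replace $v$ by the parent of that ancestor.
Now $s=\last(v)$ has depth at most $h$.
If $v=s$ we return $s$.
Otherwise we ask the template for the ancestor of $v$ at depth $h-\depth(s)$.
Thus (N1) costs a \emph{single} query to a template, and tour comparisons follow as in Section~\ref{sec:prelim}.

The topmost vertex of the component containing $v\notin W$ is the ancestor of $v$ at depth $\depth(\last(v))+1$.
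This identifies the patch of each segment, and also gives the membership test.

\paragraph{Evaluating $\last$ during the construction}
Give each $s\in W$ the weight $\omega(s)=\dist(u,s)$, and give higher priority to larger weights.
Apply Theorem~\ref{thm:static} to the sites $\partial Q$ in $Q^\triangle$ for each child $Q$ of $P$, and to the sites $\partial P$ in $G$ if $P\ne G$.
All the trees involved are already navigable.

Let $v\notin W$.
We query the structure of the child to which $v$ is internal, or the structure of $\partial P$ if $v$ is not in $P$.
In that structure no site has additive distance to $v$ below $\dist(u,v)$, and $\last(v)$ attains this value.
Every site that attains it lies on $\pi(u,v)$, and among these sites $\last(v)$ has the largest weight.
So the owner of $v$ is $\last(v)$.

\paragraph{Evaluating $\last$ afterwards}
An owner query makes polylogarithmically many calls to trees of higher level, and we cannot afford to lose such a factor at every level.
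We therefore use the above method only to build a \emph{coarse tree} $\hat T_u$, and then discard it.

The vertices of $\hat T_u$ are those of $W$ and their pairwise LCAs in $T_u$, with the ancestor relation of $T_u$.
We compute it by sorting $W$ in preorder and taking the LCAs of consecutive vertices, which requires $\Otild(|W|)$ operations (N1).
The coarse tree has $O(|W|)$ vertices, and it has bounded degree because $G$ does.
Each of its vertices $w$ stores $\last(w)$. We also store an edge centroid decomposition of $\hat T_u$.

Let $w$ be the deepest vertex of $\hat T_u$ that is an ancestor of $v$ in $T_u$, so that $\last(v)=\last(w)$.
The vertex $w$ lies below a given coarse edge if and only if the lower endpoint of this edge is an ancestor of $v$.
Three distance queries decide this.
So descending the decomposition evaluates $\last(v)$ with $O(\log n)$ distance queries, and with no recursion.

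With the basic operations in place, we apply Theorem~\ref{thm:patch} to the patchwork of Proposition~\ref{prop:tu}. This provides \textsc{FaceSearch} on $T_u$.

\subsection{Running Time Analysis}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
An ancestor query visits at most $m$ trees of increasing level, makes $O(\log n)$ distance queries in each, and ends with at most one MSSP query.
Hence all basic operations, at all levels, take time at most some fixed $\tau=\Otild(1)$.

Let $q_i$ and $t_i$ bound the calls and the time of \textsc{FaceSearch} over all MSSP trees and all trees $T_u$ with $u$ of level at least $i$.
No vertex has level $m$, so Lemma~\ref{lem:mssp} gives $q_m=O(\log n)$ and $t_m=\Otild(1)$.
By Theorem~\ref{thm:patch}(c),
\[
q_i\le 4q_{i+1}+O(\log n),\qquad t_i\le 2t_{i+1}+O(q_{i+1}\tau\log n).
\]
It follows that $q_0=O(4^m\log n)$ and $t_0=O(2^mt_m+4^m\tau\log^2n)$.
Since $m=\lceil\log\log n\rceil$, both are $\Otild(1)$.
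So all trees are navigable, with bounds that do not depend on the level.

Consequently, the applications of Theorems~\ref{thm:static} and~\ref{thm:patch} and the construction of the coarse tree take $\Otild(n^{1/m}\sqrt{r_i})$ expected time and space for a vertex of level $i$.
There are $O(n/\sqrt{r_i})$ such vertices.
The total over all levels is $\Otild(n^{1+1/m})=n^{1+o(1)}$.
The distance oracle and the MSSP structures also take $n^{1+o(1)}$ time and space.
\end{proof}

\section{Maintaining a Changing Set of Sites}\label{sec:dynamic}

By Theorems~\ref{thm:oracle} and~\ref{thm:all}, both Theorem~\ref{thm:static} and Corollary~\ref{cor:cover} now apply to every set of sites in $G$.
In this section we complete the proof of Theorem~\ref{thm:main} and derive its applications.

\subsection{Insertions and Deletions}

We follow Chan~\cite{Chan}, with covers in place of shallow cuttings.
A site is \emph{live} from its insertion until its deletion. A later insertion at the same vertex creates a new site.

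\paragraph{Groups.}
Let $S$ be a set of live sites and let $J=\lceil\log_2|S|\rceil$.
Let $\Lambda=\Otild(1)$ be such that the total size in Corollary~\ref{cor:cover} is at most $\Lambda$ times the number of sites.
We build a \emph{group} on $S$ as follows.
Set $S_J=S$.
For $j=J,\dots,1$, compute a $2^j$-cover $\mathcal L_j$ of $S_j$.
Let $S_{j-1}$ consist of the sites of $S_j$ that appear in at most $2J\Lambda$ of its lists, and erase all other sites from these lists.
Finally, build the structure of Theorem~\ref{thm:static} on $S_0$, and declare the sites of $S_0$ \emph{active} in the group.

Each step discards at most $|S|/(2J)$ sites, so $|S_0|\ge|S|/2$.
We build another group on $S\setminus S_0$, and so on.
The result is a \emph{batch} of $O(\log n)$ groups, computed in $\Otild(|S|)$ expected time, in which each site of $S$ is active exactly once.
In every group, each site appears in $\Otild(1)$ lists, and we store pointers to them.

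\paragraph{The operations.}
Insertions use the logarithmic method~\cite{BS}.
We keep slots $0,1,\dots$, where slot $a$ is empty or holds a batch built on at most $2^a$ sites.
For the $i$-th insertion, let $2^a$ be the largest power of two dividing $i$.
We build a batch in slot $a$ on the new site and the active sites of slots $0,\dots,a-1$, and empty these slots.

Every list has a counter, initially zero.
To delete a site, we make it inactive and increment the counter of every list containing it, in every group.
When the counter of a list of $\mathcal L_j$ reaches $2^{j-1}$, the list \emph{expires}.
Each site of the list that is active in the list's group then becomes inactive there, and is inserted again.
Thus, between operations, every live site is active in exactly one group, and it is in no expired list of that group.

To answer a query at $v$, we find the owner of $v$ in the set $S_0$ of each group.
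We return the nearest of those owners that are live.

\begin{lemma}\label{lem:chan}
If all the computed covers are valid, then every query returns the nearest live site.
\end{lemma}
\begin{proof}
Let $p$ be the live site nearest to $v$, and consider the group in which $p$ is active.
Let $\rho_j$ be the rank of $p$ in $S_j$ when the sites are ordered by nearness to $v$.
Since $\rho_J\le2^J$, there is a smallest $j$ with $\rho_j\le2^j$.
If $j=0$, then $p$ owns $v$ in $S_0$, and the query returns $p$.

Suppose that $j\ge1$.
When $\mathcal L_j$ was computed, one of its lists contained $p$ and all the sites of $S_j$ that beat $p$ at $v$.
Those among them that belong to $S_{j-1}$ were not erased from this list.
Since $\rho_{j-1}>2^{j-1}$, the list retained $p$ and at least $2^{j-1}$ sites that beat $p$ at $v$.
These sites were live when the group was built, and by the choice of $p$ they have all been deleted since.
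So the list has expired, which contradicts that $p$ is active in the group.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Each cover is computed with fresh random bits, and with high probability it is valid for all vertices at once, however its input was chosen.
Correctness follows from Lemma~\ref{lem:chan} and a union bound.

Periodically we restart the structure by inserting the live sites into empty slots.
If there are $\sigma$ sites at a restart, the next restart comes after $\lfloor\sigma/2\rfloor+1$ updates.
Let $N$ be the number of insertions in such a period, including the initial and the repeated ones.
There are $O(\log N\log n)$ groups at any time, so a deletion increments $\Otild(\log N)$ counters.
A list of $\mathcal L_j$ causes $O(2^j\log n)$ insertions after $2^{j-1}$ increments.
Hence $N\le(\sigma+1)\cdot\Otild(\log N)$, and as $\sigma\le n$ we get $N=\Otild(\sigma+1)$.

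Slot $a$ is built at most $N/2^a$ times, each time in $\Otild(2^a)$ expected time.
So the period takes $\Otild(N)$ expected time, which is $\Otild(1)$ per update.
The space is $\Otild(N)$, which is nearly linear in the current number of sites.
A query takes $\Otild(1)$ time in each of $O(\log^2n)$ groups.
\end{proof}

\subsection{Application to Dynamic Distance Oracles}

We use the following theorem of Eppstein~\cite{Eppstein}.
Let $\phi$ be any function on pairs.
Suppose that a set $X$ can be maintained under insertions and deletions while reporting, for a given $y$, the $x\in X$ that minimizes $\phi(x,y)$.
Suppose that the same holds with the roles of the arguments exchanged, and that each operation takes amortized time $\theta$.
Then the pair minimizing $\phi$ over two changing sets of size at most $k$ can be maintained in $O(\theta\log^2k)$ amortized time per update.

\begin{proof}[Proof of Theorem~\ref{thm:extra}]
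Preprocess $G$ and its reverse as in Theorem~\ref{thm:main}.
Let $Z$ consist of $u$ and the endpoints of $F$.
Consider the graph on $Z$ that has the edges of $F$ and, for each ordered pair $x,y$, an edge of length $\dist_G(x,y)$.
Its distances are those of $G+F$.
We run Dijkstra's algorithm on it from $u$.

The edges of $F$ are relaxed explicitly, using a heap.
For the other edges, each step needs the minimum of $\phi(x,y)=\ell(x)+\dist_G(x,y)$ over settled vertices $x$ and unsettled vertices $y$, where $\ell(x)$ is the final label of $x$.
We keep the settled vertices as sites of weight $\ell(x)$ in $G$, and the unsettled ones as sites of weight zero in the reverse of $G$.
Theorem~\ref{thm:main} then provides both structures required by Eppstein's theorem, with $\theta=\Otild(1)$.
So the algorithm takes $\Otild(k)$ expected time.

Finally, $\dist_{G+F}(u,v)=\min_{x\in Z}\bigl(\ell(x)+\dist_G(x,v)\bigr)$, which is one nearest site query.
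\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tradeoff}]
Divide the updates into phases of $k$.
At the start of a phase, let $G$ consist of the present edges that will not be deleted during the phase.
This graph is planar and known to us.
We preprocess it as in Theorem~\ref{thm:extra}, at an expected amortized cost of $n^{1+o(1)}/k$ per update.
Throughout the phase the current graph is $G+F$ for a set $F$ of at most $k$ edges, so Theorem~\ref{thm:extra} answers the queries.\footnote{Unannounced weight decreases can be supported too. We add a parallel edge to $F$, and drop the old edge at the end of the phase.}
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AD} A.~Abboud and S.~Dahlgaard. Popular conjectures as a barrier for dynamic planar graph algorithms. In \emph{FOCS}, 2016.

\bibitem{AAS} P.~K. Agarwal, L.~Arge, and F.~Staals. Improved dynamic geodesic nearest neighbor searching in a simple polygon. In \emph{SoCG}, 2018.

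\bibitem{AHLT} S.~Alstrup, J.~Holm, K.~de~Lichtenberg, and M.~Thorup. Maintaining information in fully dynamic trees with top trees. \emph{ACM Trans. Algorithms}, 2005.

\bibitem{BS} J.~L. Bentley and J.~B. Saxe. Decomposable searching problems I: Static-to-dynamic transformation. \emph{J. Algorithms}, 1980.

\bibitem{BGMPW} I.~Boneh, S.~Golan, S.~Mozes, D.~Prigan, and O.~Weimann. Faster construction of a planar distance oracle with $\tilde O(1)$ query time. In \emph{ICALP}, 2025.

\bibitem{Cabello} S.~Cabello. Subquadratic algorithms for the diameter and the sum of pairwise distances in planar graphs. \emph{ACM Trans. Algorithms}, 2019.

\bibitem{CCE} S.~Cabello, E.~W. Chambers, and J.~Erickson. Multiple-source shortest paths in embedded graphs. \emph{SIAM J. Comput.}, 2013.

\bibitem{Chan} T.~M. Chan. A dynamic data structure for 3-D convex hulls and 2-D nearest neighbor queries. \emph{J. ACM}, 2010.

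\bibitem{JACM} P.~Charalampopoulos, P.~Gawrychowski, Y.~Long, S.~Mozes, S.~Pettie, O.~Weimann, and C.~Wulff-Nilsen. Almost optimal exact distance oracles for planar graphs. \emph{J. ACM}, 2023.

\bibitem{CK} P.~Charalampopoulos and A.~Karczmarz. Single-source shortest paths and strong connectivity in dynamic planar graphs. \emph{J. Comput. Syst. Sci.}, 2022.

\bibitem{Clarkson} K.~L. Clarkson. A randomized algorithm for closest-point queries. \emph{SIAM J. Comput.}, 1988.

\bibitem{CS} K.~L. Clarkson and P.~W. Shor. Applications of random sampling in computational geometry, II. \emph{Discrete Comput. Geom.}, 1989.

\bibitem{DPW} D.~Das, M.~Probst Gutenberg, and C.~Wulff-Nilsen. A near-optimal offline algorithm for dynamic all-pairs shortest paths in planar digraphs. In \emph{SODA}, 2022. arXiv:2606.01809.

\bibitem{Eppstein} D.~Eppstein. Dynamic Euclidean minimum spanning trees and extrema of binary functions. \emph{Discrete Comput. Geom.}, 1995.

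\bibitem{EGM} D.~Eppstein, M.~T. Goodrich, and N.~Mamano. Reactive proximity data structures for graphs. In \emph{LATIN}, 2018.

\bibitem{EFL} J.~Erickson, K.~Fox, and L.~Lkhamsuren. Holiest minimum-cost paths and flows in surface graphs. In \emph{STOC}, 2018.

\bibitem{EFW} J.~Evald, V.~Fredslund-Hansen, and C.~Wulff-Nilsen. Near-optimal distance oracles for vertex-labeled planar graphs. In \emph{ISAAC}, 2021.

\bibitem{GKMSW} P.~Gawrychowski, H.~Kaplan, S.~Mozes, M.~Sharir, and O.~Weimann. Voronoi diagrams on planar graphs, and computing the diameter in deterministic $\tilde O(n^{5/3})$ time. \emph{SIAM J. Comput.}, 2021.

\bibitem{HLWY} D.~Hermelin, A.~Levy, O.~Weimann, and R.~Yuster. Distance oracles for vertex-labeled graphs. In \emph{ICALP}, 2011.

\bibitem{KMRSS} H.~Kaplan, W.~Mulzer, L.~Roditty, P.~Seiferth, and M.~Sharir. Dynamic planar Voronoi diagrams for general distance functions and their algorithmic applications. \emph{Discrete Comput. Geom.}, 2020.

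\bibitem{Klein} P.~N. Klein. Multiple-source shortest paths in planar graphs. In \emph{SODA}, 2005.

\bibitem{KMS} P.~N. Klein, S.~Mozes, and C.~Sommer. Structured recursive separator decompositions for planar graphs in linear time. In \emph{STOC}, 2013.

\bibitem{LOPSZ} J.~{\L}\c{a}cki, J.~O\'cwieja, M.~Pilipczuk, P.~Sankowski, and A.~Zych. The power of dynamic distance oracles: Efficient dynamic algorithms for the Steiner tree. In \emph{STOC}, 2015.

\bibitem{LM} I.~Laish and S.~Mozes. Efficient dynamic approximate distance oracles for vertex-labeled planar graphs. \emph{Theory Comput. Syst.}, 2019.

\bibitem{LMN} M.~Li, C.~C.~C. Ma, and L.~Ning. $(1+\epsilon)$-distance oracles for vertex-labeled planar graphs. In \emph{TAMC}, 2013.

\bibitem{MP} S.~Mozes and D.~Prigan. Distances in planar graphs are almost for free! arXiv:2603.26313, 2026.

\bibitem{MS} S.~Mozes and E.~E. Skop. Efficient vertex-label distance oracles for planar graphs. \emph{Theory Comput. Syst.}, 2018.

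\bibitem{PLW} M.~Pilipczuk, E.~J. van Leeuwen, and A.~Wiese. Quasi-polynomial time approximation schemes for packing and covering problems in planar graphs. In \emph{ESA}, 2018.

\bibitem{ZP} D.~W. Zheng and D.~Prigan. Faster planar diameter using pseudoline envelopes. arXiv:2611.05019, 2026.

\end{thebibliography}

\end{document}
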